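# Simple spectrum of random matrices and random graphs, down to the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a random $n\times n$ Hermitian matrix whose entries above the diagonal are independent, with atoms of mass at most $1-\mu$. We prove that $M$ has a repeated eigenvalue with probability at most $ne^{-c\mu n}$, where $c>0$ is absolute. No moment assumptions are made. We also determine, for every $p=p(n)$, when the random graph $G(n,p)$ has simple spectrum.

## 1. Introduction

A Hermitian matrix has *simple spectrum* if its eigenvalues are distinct. Tao and Vu [TV] considered symmetric matrices with iid entries above the diagonal, having atoms of mass at most $1-\mu$ for a fixed $\mu>0$. They proved that a repeated eigenvalue has probability at most $n^{-A}$, for every fixed $A$ and large $n$. This settled Babai's conjecture that $G(n,1/2)$ has simple spectrum with high probability (w.h.p.), that is, with probability $1-o(1)$.

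The main later bounds on the probability of a repeated eigenvalue assume subgaussian tails.

- Nguyen, Tao and Vu [NTV] obtained $\exp(-n^c)$ for Wigner matrices and dense random graphs.
- Campos, Jenssen, Michelen and Sahasrabudhe [CJMS] obtained $e^{-cn}$ for iid centred subgaussian entries of variance one. For related work of Song and Wang on non-identically distributed subgaussian entries, see the account in [LYY].
- Luh and Vu [LV] treated sparse matrices and $G(n,p)$ for $p\ge n^{-1+\delta}$.
- Lopatto and Luh [LL] reached $p\ge C(\log n)^{7+\nu}/n$, with the bound $\exp(-\frac12(np)^{1/(7+\nu)})$. They suggested that the optimal bound is $e^{-cnp}$ [LL, Remark 2.5].

Under the atom assumption alone, with $\mu$ fixed, Liang, Yu and Yu [LYY] recently proved exponential bounds for the corank. This controls the multiplicity of one prescribed eigenvalue, but not of all eigenvalues at once.

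We prove the following results.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $M$ be a random $n\times n$ real symmetric or complex Hermitian matrix. Suppose that its entries above the diagonal are independent and that $\mathbb P(M_{ij}=x)\le1-\mu$ for all $i<j$ and all $x$. The diagonal may have any joint law independent of these entries. Then*
$$\mathbb P(M\text{ has a repeated eigenvalue})\le ne^{-c\mu n}.$$

Here $\mu$ may depend on $n$. For fixed $\mu$ this is an exponential bound in the full generality of [TV]. For $\mu\ge C\log n/n$ it gives $e^{-c\mu n/2}$, which proves the bound suggested by Lopatto and Luh. The exponent is optimal up to the constant: for $\mu\le1/2$, two given vertices of $G(n,\mu)$ are isolated with probability at least $e^{-3\mu n}$.

Call a vertex *universal* if it is adjacent to all others. Two isolated vertices make $0$ a repeated eigenvalue, and three universal vertices make $-1$ a repeated eigenvalue. For random graphs these obstructions decide the question.

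**Theorem 2.** *For every $p=p(n)\in[0,1]$, the following holds w.h.p. The graph $G(n,p)$ has simple spectrum if and only if it has at most one isolated vertex and at most two universal vertices.*

Combined with the Poisson limit for isolated vertices [ER], this gives, for fixed $x\in\mathbb R$,
$$\mathbb P(G(n,p)\text{ has simple spectrum})\to\begin{cases}(1+e^{-x})\,e^{-e^{-x}}&\text{if }p=\frac{\log n+x}{n},\\[3pt](1+e^{-x}+\frac12e^{-2x})\,e^{-e^{-x}}&\text{if }1-p=\frac{\log n+x}{n}.\end{cases}$$

We deduce Theorem 2 from a result that holds below the connectivity threshold. We identify a graph with its adjacency matrix and write $\mathbf J$ for the all-ones matrix.

**Theorem 3.** *Fix $\varepsilon>0$, and let $G\sim G(n,p)$ with $(\frac12+\varepsilon)\frac{\log n}{n}\le p\le\frac12$. Then w.h.p. every nonzero eigenvalue of $G$ is simple, and so is every nonzero eigenvalue of $G-\mathbf J$.*

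The constant $\frac12$ is sharp, because at $p=(\frac12-\varepsilon)\log n/n$ there are many isolated edges. Our results concern exact multiplicities and do not estimate the sizes of eigenvalue gaps.

**Method and credit.** As in [TV], we show that eigenvectors of a minor are unlikely to be orthogonal to the deleted column. We count exceptional eigenvectors by comparison with a sparser random matrix, an idea of Kahn, Komlós and Szemerédi [KKS] that builds on Halász [H]. Comparison matrices with two off-diagonal blocks appear in [CJMS]. In [LYY] they are combined with invertible principal blocks and a corank estimate. Lemmas 9 and 10 are versions of results of Hunter, Kwan, Sauermann and Sawhney [HKSS] (see also Polavarapu [P]), proved here with the dependence on sparsity that we need.

There are two main new ingredients. Section 3 gives a counting argument, based on matrix pencils and an extremal choice of submatrix, that treats all eigenvalues at once. Section 5 compares $G(n,p)$ with signed sums of boundedly many permutation matrices, which yields the sharp threshold.

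## 2. Preliminaries

We work over $\mathbb F=\mathbb R$ or $\mathbb C$. We write $M_{I,J}$ for a submatrix, $M_I=M_{I,I}$, and $\operatorname{null}$ for the dimension of the kernel. The empty matrix is invertible.

### 2.1 Reduction to Bernoulli entries

We use a Bernoulli decomposition (compare [AGKW]). Let $0<p\le\frac12$, and let $\xi$ have atoms of mass at most $1-p$. Then $\xi$ has the law of $a+(a'-a)g$, where $a\ne a'$ almost surely and $g\sim\mathrm{Bernoulli}(p)$ is independent of the pair $(a,a')$.

To see this, apply a Borel bijection to assume that $\xi$ is real.

- If all atoms have mass at most $\frac12$, let $Q$ be the quantile function. Take $a=Q(t)$ and $a'=Q(t+\frac12\bmod1)$, with $t$ uniform on $(0,1)$.
- If an atom $x_0$ has mass $w>\frac12$, let $y$ have the law of $\xi$ given $\xi\neq x_0$. Take $(a,a')=(x_0,y)$ with probability $(w-p)/(1-2p)$, and $(a,a')=(y,x_0)$ otherwise.

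Apply this to each entry with $p=\min(\mu,\frac12)$, and condition on the pairs and on the diagonal. It then suffices to study Hermitian matrices with deterministic diagonal and
$$M_{ij}=a_{ij}+b_{ij}g_{ij}\qquad(i\ne j).\tag{1}$$
Here $a_{ij}$ and $b_{ij}\ne0$ are deterministic, and the $g_{ij}$ are the edge indicators of $G\sim G(n,p)$.

**Standing assumptions.** The matrix $M$ has the form (1), with $p\le\frac12$ and $d:=pn\ge\frac12\log n$. A constant $\eta\in(0,\frac1{10}]$ is fixed, and $n$ is large in terms of all fixed constants. All estimates are uniform in $p$, in $a_{ij},b_{ij}$ and in the diagonal.

### 2.2 Anticoncentration

We use *Odlyzko's bound*: a vector with independent coordinates, each with atoms of mass at most $\gamma$, lies in a given subspace of codimension $j$ with probability at most $\gamma^j$. Indeed, on that subspace some $j$ coordinates are determined by the others.

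Let $\mathrm{Sk}(t)$ be the law of the difference of two independent Poisson variables of mean $t/2$. Its characteristic function is $e^{-t(1-\cos x)}$. Its largest atom is therefore at $0$, with mass
$$\beta(t)=\frac1{2\pi}\int_0^{2\pi}e^{-t(1-\cos x)}\,dx.$$
The function $\beta$ decreases strictly from $1$ to $0$. For $t\le1$ we have $\beta(t)\le1-te^{-t}\le e^{-t/3}$.

Let $u_1,\dots,u_N\in\mathbb F^D$. Their coordinates, together with $1$, generate a free abelian group $\Lambda$ of finite rank. Its dual $\Gamma$ is a torus, which we write additively and equip with Haar probability measure. Regard $\theta\in\Gamma^D$ as a character of $\Lambda^D$ with values in the unit circle, and put
$$\psi(\theta)=\sum_l\bigl(1-\operatorname{Re}\theta(u_l)\bigr)=\tfrac12\sum_l|1-\theta(u_l)|^2.$$
For independent $\epsilon_l\sim\mathrm{Sk}(t)$, Fourier inversion gives
$$\varphi(t):=\mathbb P\Bigl(\sum_l\epsilon_lu_l=0\Bigr)=\int_{\Gamma^D}e^{-t\psi}.$$
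Since $|1-p+pe^{ix}|\le e^{-(p/2)(1-\cos x)}$, independent Bernoulli$(p)$ variables $g_l$ satisfy
$$\sup_y\mathbb P\Bigl(\sum_lg_lu_l=y\Bigr)\le\varphi(p/2).\tag{2}$$
If $D=1$ and $s$ of the $u_l$ are nonzero, Hölder's inequality bounds (2) by $\beta(ps/2)$.

### 2.3 Two typical events

Let $\mathcal N$ be the event that $\operatorname{null}(M_J-\lambda)\le\eta n/8$ for all $J\subset[n]$ and all $\lambda\in\mathbb R$.

Let $e(S,T)$ count the edges of $G$ between $S$ and $T$. For $U\subset[n]$, let $\mathcal E_U$ be the event that
$$e(S,T)\ge\tfrac12p|S||T|-3n\quad\text{for all disjoint }S,T\subset U.$$
Write $\mathcal E=\mathcal E_{[n]}$.

**Lemma 4.** *Each of $\mathcal E$ and $\mathcal N$ has probability at least $1-e^{-n}$.*

*Proof.* We have $\mathbb E\exp(-e(S,T))\le\exp(-p|S||T|/2)$. Markov's inequality and a union bound give $\mathbb P(\mathcal E^c)\le3^ne^{-3n}$.

Suppose that $\operatorname{null}(M_J-\lambda)=h>\eta n/8$. A Hermitian matrix of rank $r$ has an invertible principal submatrix of order $r$. So $J=J_0\sqcup\{i\}\sqcup Q$, where $|Q|=h-1$, the matrix $M_{J_0}-\lambda$ is invertible, and its Schur complement in $M_J-\lambda$ vanishes. Hence $\lambda$ is an eigenvalue of $M_{J_0\cup\{i\}}$, and
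$$M_Q=\lambda+M_{Q,J_0}(M_{J_0}-\lambda)^{-1}M_{J_0,Q}.$$
Given $J_0,i,Q$ and the entries outside $Q\times Q$, this leaves at most $n$ possible values of $M_Q$. Each has probability at most $(1-p)^{\binom{h-1}2}$. Thus $\mathbb P(\mathcal N^c)\le n^23^ne^{-\eta^2dn/200}\le e^{-n}$. ∎

### 2.4 Eigenvectors with many zeros

A vector in $\mathbb F^n$ is *dense* if it has at most $\eta n/4$ zero coordinates. An eigenvalue is *dense* if all its eigenvectors are dense.

An eigenvector $v$ is *minimal* if its support is minimal under inclusion among eigenvectors with the same eigenvalue. Every vector of that eigenspace supported in $\operatorname{supp}v$ is then a multiple of $v$.

**Lemma 5.** *(a) Fix $\vartheta\in(0,1]$. With probability $1-e^{-\Omega(n)}$, every eigenvalue that is not dense has an eigenvector with at most $\vartheta/p$ nonzero coordinates.*

*(b) If $d\ge C\log n$, with $C$ large in terms of $\eta$, then all eigenvalues are dense with probability $1-e^{-\Omega(d)}$.*

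*Proof.* An eigenvalue $\lambda$ that is not dense has a minimal eigenvector $v$ whose support $I$ has size $s<(1-\eta/4)n$. On $\mathcal N$, the space $\ker(M_I-\lambda)$ has dimension at most $\min(s,\eta n/8)$. By minimality, there is $Q\subset I^c$ of at most this size such that $v_I$ spans $\ker(M_I-\lambda)\cap\ker M_{Q,I}$.

Given $I,Q,M_I$ and $M_{Q,I}$, there are at most $n$ candidates for $v$ up to scaling. At least $\eta n/8$ further independent rows of $M_{I^c,I}$ must annihilate $v_I$. By (2), the probability that $\mathcal N$ holds and such a $v$ exists with support size $s$ is at most
$$n\,(en/s)^{2s}\,\beta(ps/2)^{\eta n/8}.\tag{3}$$

If $\vartheta/p<s\le n/\sqrt d$, then $(en/s)^{2s}=e^{o(n)}$ and $\beta(ps/2)\le\beta(\vartheta/2)<1$. If $s>n/\sqrt d$, then $(en/s)^{2s}\le e^{2n}$ and $\beta(ps/2)=o(1)$. Summing (3) over $s>\vartheta/p$ proves (a).

For $s\le1/p$, the bound (3) is at most $(e^2n^3e^{-\eta d/48})^s$. Summing (3) over all $s$ proves (b). ∎

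## 3. Counting structured eigenvectors

A **test system** with parameters $L,\kappa>0$ consists of a discrete random $U\times U$ matrix $H_U$ for each $U\subset[n]$ with $|U|\ge\eta n$. These matrices are independent of $M$ and satisfy $\mathbb P(H_U=0)>0$. Put
$$q_U(v)=\mathbb P(H_Uv_U=0).$$
We require that $\eta L\ge4(\kappa+1)$ and that the following hold for every such $U$.

- **(R)** $\mathbb E\exp(L\operatorname{null}H_U)\le e^{\kappa n}$.
- **(C)** $\mathbb P(\mathcal E_U\text{ and }M_Uv_U=y)\le e^{-(\kappa+4)n}q_U(v)$ for all dense $v\in\mathbb F^n$ and all $y\in\mathbb F^U$.

We construct test systems in Sections 4 and 5. Here we show how they control repeated dense eigenvalues.

### 3.1 Determining an eigenpair from some rows

Let $K\subset\mathbb F^n$ be a subspace and let $0\ne v\in K$. Let $K_v$ be the space of vectors of $K$ supported in $\operatorname{supp}v$. For $J\subset[n]$ and $t\in\mathbb R$, define
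$$\Phi_J(t):K_v\to\mathbb F^J,\qquad x\mapsto((M-t)x)_J.$$
We say that $J$ **pins** $(\lambda,v)$ in $K$ if $\ker\Phi_J(\lambda)=\mathbb Fv$ and $\Phi_J(t)$ is injective for some $t$. We always count $v$ up to scaling.

This property depends only on the rows of $M$ indexed by $J$. Given $K$, $J$ and these rows, **at most $n2^n$ pairs are pinned**. Indeed, once the support is fixed, $\lambda$ must be a root of a fixed nonzero maximal minor of $\Phi_J(t)$. This minor is a polynomial of degree at most $n$, and $\lambda$ determines $v$.

If $J$ pins an eigenpair of $M$, then so does every superset of $J$.

Call $U\subset[n]$ *admissible for $\lambda$* if $M_{U^c}-\lambda$ is invertible.

**Lemma 6.** *Assume $\mathcal N$. Let $v\in K$ be a minimal eigenvector for a dense eigenvalue $\lambda$. Let $U$ be admissible for $\lambda$, and suppose that*
$$\dim\{x\in K:((M-\lambda)x)_{U^c}=0\}\le j\le|U|-2\eta n.$$
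*Then there is an admissible $U'\subset U$ with $|U\setminus U'|\le j+\min(j,\eta n/8)$ whose complement pins $(\lambda,v)$ in $K$.*

*Proof.* By minimality, $\ker\Phi_{[n]}(\lambda)=\mathbb Fv$. We can therefore add at most $j-1$ indices to $U^c$ to obtain a set $J$ with $\ker\Phi_J(\lambda)=\mathbb Fv$.

Take $t\ne\lambda$ close to $\lambda$. Then $\Phi_J(t)$ has nullity at most one, and $\Phi_{[n]}(t)$ is injective. After adding at most one more index, $J$ pins $(\lambda,v)$. At this point $\operatorname{null}(M_J-\lambda)\le\min(j,\eta n/8)$, by admissibility of $U$ and by $\mathcal N$.

Suppose that $0\ne x\in\ker(M_J-\lambda)$ and $|J^c|\ge\eta n$. Extended by zeros, $x$ is not dense, so it is not a $\lambda$-eigenvector of $M$. Thus $M_{i,J}x\ne0$ for some $i\notin J$. The column $M_{J,i}$ then lies outside the range of $M_J-\lambda$. Adding $i$ to $J$ raises the rank by two, and so lowers the nullity by one.

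Repeat this until $M_J-\lambda$ is invertible. It takes at most $\min(j,\eta n/8)$ steps, and $|J^c|\ge\eta n$ holds throughout. Take $U'=J^c$. ∎

### 3.2 The main estimate

**Proposition 7.** *Suppose that $M$ has a test system with parameters $L,\kappa$. Let $\nu$ be a deterministic, finitely supported measure on $\mathbb F^n$ of mass at most one. Suppose that $\nu(W)\le\sigma$ for every subspace $W$ with $\dim W<5\eta n$. Then, with probability at least $1-3e^{-n}$, every minimal eigenvector $v$ of every dense eigenvalue satisfies*
$$\nu(v^\perp)\le\sigma+e^{-\eta L/24}.\tag{4}$$

*Proof.* For a subspace $K$, define
$$Z(K)=\mathbf 1_{\mathcal E}\sum_{|U|\ge\eta n}\ \sum_{(\lambda,v)}\frac1{q_U(v)}.$$
The inner sum is over the eigenpairs of $M$, with $v$ dense, that $U^c$ pins in $K$.

Fix $K$ and $U$, and condition on the entries outside $U\times U$. This determines the pinned pairs, of which there are at most $n2^n$. For each pair, the equation $Mv=\lambda v$ prescribes $M_Uv_U$. Since $\mathcal E\subset\mathcal E_U$, condition (C) gives
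$$\mathbb EZ(K)\le n4^ne^{-(\kappa+4)n}.\tag{5}$$

Let $K_U=\{x\in\mathbb F^n:H_Ux_U=0\}$ and $\ell=\lceil5\eta n\rceil$. Define a function of $M$ by
$$Z^*=\sum_{|U|\ge\eta n}\mathbb E_{H_U}\bigl[e^{L\operatorname{null}H_U}Z(K_U)\bigr]+\int Z(\{x_1,\dots,x_\ell\}^\perp)\,d\nu^{\otimes\ell}.$$
By (R) and (5),
$$\mathbb EZ^*\le(2^ne^{\kappa n}+1)\,n4^ne^{-(\kappa+4)n}\le\tfrac12e^{-n}.$$

Now fix a realization of $M$ in $\mathcal E\cap\mathcal N$ for which (4) fails for a minimal eigenvector $v$ of a dense eigenvalue $\lambda$. By Markov's inequality and Lemma 4, it suffices to show that $Z^*\ge\frac12$. Put $\alpha=\eta L/4$, so that $\alpha\ge\kappa+1$.

*Case 1: every admissible $U$ with $|U|\ge4\eta n$ has $q_U(v)\le e^{-\alpha\eta n}$.*

Since (4) fails, $\nu(v^\perp\setminus W)\ge e^{-\alpha/6}$ whenever $\dim W<5\eta n$. The linearly independent $\ell$-tuples in $v^\perp$ therefore have $\nu^{\otimes\ell}$-measure at least $e^{-\alpha\ell/6}\ge e^{-\alpha\eta n}$.

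For such a tuple, $K=\{x_1,\dots,x_\ell\}^\perp$ contains $v$ and has dimension $n-\ell$. Apply Lemma 6 with $U=[n]$ and $j=n-\ell$. It gives an admissible $U'$ with $|U'|\ge4\eta n$ whose complement pins $(\lambda,v)$ in $K$. Hence $Z(K)\ge e^{\alpha\eta n}$, and so $Z^*\ge1$.

*Case 2: some admissible $U_0$ with $|U_0|\ge4\eta n$ has $q_{U_0}(v)>e^{-\alpha\eta n}$.*

Among admissible sets of size at least $\eta n$, choose $U$ to maximize $q_U(v)e^{\alpha|U|}$. The maximum is at least $e^{3\alpha\eta n}$, so $|U|\ge3\eta n$ and $q_U(v)\ge e^{-\alpha n}$. By (R),
$$\mathbb P(\operatorname{null}H_U>\eta n/2)\le e^{\kappa n-2\alpha n}\le\tfrac12q_U(v).$$
Thus, with probability at least $\frac12q_U(v)$, we have both $H_Uv_U=0$ and $j:=\operatorname{null}H_U\le\eta n/2$.

Fix such an $H_U$. As $U$ is admissible, a vector $x$ with $((M-\lambda)x)_{U^c}=0$ is determined by $x_U$. Such vectors in $K_U$ therefore form a space of dimension at most $j$. Lemma 6 gives an admissible $U'\subset U$ with $|U\setminus U'|\le2j$ whose complement pins $(\lambda,v)$ in $K_U$.

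Since $|U'|\ge2\eta n$, the choice of $U$ gives
$$q_{U'}(v)\le e^{2\alpha j}q_U(v)\le e^{Lj}q_U(v).$$
Hence $e^{Lj}Z(K_U)\ge1/q_U(v)$. Averaging over $H_U$ gives $Z^*\ge\frac12$. ∎

**Corollary 8.** *Let $\widehat M$ be a matrix of the form (1) of order $n+1$. Suppose that each $n\times n$ principal submatrix has a test system with parameters $L,\kappa$. Let $X_i\in\mathbb F^n$ be column $i$ of $\widehat M$ without its diagonal entry. Suppose that*
$$\mathbb P(X_i\in W\text{ and }\deg(i)\ge d/5)\le\sigma$$
*for every $i$ and every subspace $W$ with $\dim W<5\eta n$, where degrees refer to the underlying graph. Then*
$$\mathbb P(\widehat M\text{ has a repeated dense eigenvalue})\le4(n+1)e^{-n}+n(n+1)\bigl(\sigma+e^{-\eta L/24}\bigr).$$

*Proof.* Assume the event $\mathcal E$ for $\widehat M$, which fails with probability at most $e^{-n}$. Then more than half of the vertices have degree at least $d/5$. Otherwise, a set $S$ of $\lceil(n+1)/2\rceil$ vertices of smaller degree would satisfy
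$$e(S,S^c)\ge|S|d/4-3(n+1)>|S|d/5,$$
which is impossible.

Let $\lambda$ be a repeated dense eigenvalue, with an eigenvector $w$. There is a vertex $i$ with $w_i\ne0$ and $\deg(i)\ge d/5$. Delete row and column $i$ to obtain $M$. Some $\lambda$-eigenvector of $\widehat M$ vanishes at $i$, so $\lambda$ is an eigenvalue of $M$.

Since $w_i\ne0$, the equation $\widehat Mw=\lambda w$ puts $X_i$ in the range of $M-\lambda$. So every $v\in\ker(M-\lambda)$ is orthogonal to $X_i$, and extends by zero to a vector of $\ker(\widehat M-\lambda)$. In particular, $\lambda$ is a dense eigenvalue of $M$.

For each fixed $i$, the column $X_i$ is independent of $M$. Choose, as a function of $M$, one minimal eigenvector for each dense eigenvalue of $M$. We have shown that, for some $i$, $\deg(i)\ge d/5$ and $X_i$ is orthogonal to one of these at most $n$ vectors. Apply Proposition 7 with $\nu(\cdot)=\mathbb P(X_i\in\cdot\,,\ \deg(i)\ge d/5)$, and sum over the vectors and over $i$. ∎

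**Notation for Sections 4 and 5.** For each $U$ with $|U|\ge\eta n$, fix disjoint sets $S,T\subset U$ of size $m=\lfloor|U|/2\rfloor$. Then $0.45\eta n\le m\le n/2$. A dense vector has at least $m-\eta n/4\ge m/4$ nonzero coordinates in $T$.

Given an $S\times T$ matrix $H$, let $H_U$ have blocks $H$ on $S\times T$ and $H^*$ on $T\times S$, and zeros elsewhere. Then
$$\operatorname{null}H_U\le2\operatorname{null}H+1.\tag{6}$$

## 4. Proof of Theorem 1

We use Kneser's inequality [K]: nonempty compact subsets $A,B$ of a torus satisfy $|A+B|\ge\min(1,|A|+|B|)$, where $|\cdot|$ is Haar probability measure.

**Lemma 9.** *In the setting of §2.2, let $j\le D$, and let $E_1,\dots,E_j\subset[N]$ be disjoint sets of size $s\ge1$. Suppose that for $l\in E_i$, the $i$th coordinate is the only nonzero one among the first $j$ coordinates of $u_l$. Then, for all $t>0$,*
$$\varphi(t)\le\gamma^j\varphi(t/8),\qquad\text{where }\gamma=\max\bigl(\tfrac12,\beta(st/2)\bigr).$$

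*Proof.* We first prove an inequality on $\Gamma$. Let $f,f',h$ be positive continuous functions with $h(x+y)\ge\sqrt{f(x)f'(y)}$. Let $w,w'$ take values in $[0,2]$ and have integral at most one. We claim that
$$\int h\ge\Bigl(\int fw\int f'w'\Bigr)^{1/2}.\tag{7}$$
By scaling, assume $\max f=\max f'=1$. For $0<r<1$, put $A=\{f\ge r\}$ and $B=\{f'\ge r\}$. Then $\{h\ge r\}\supset A+B$, so
$$|\{h\ge r\}|\ge\min(1,|A|+|B|)\ge\tfrac12\int_Aw+\tfrac12\int_Bw'.$$
Integrating over $r$ and applying the AM–GM inequality proves (7).

For $i\le j$, define
$$w_i(\theta)=\gamma^{-1}\exp\Bigl(-\frac t2\sum_{l\in E_i}(1-\operatorname{Re}\theta(u_l))\Bigr),$$
and put $w_i=1$ for $i>j$. Then $w_i\le2$, and $w_i$ does not depend on $\theta_1,\dots,\theta_{i-1}$. For $l\in E_i$, the value $\theta(u_l)$ is uniform on the circle as $\theta_i$ varies. Hölder's inequality therefore gives $\int w_i\,d\theta_i\le1$.

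Let $f_0=e^{-t\psi/2}$ and $h_0=e^{-t\psi/8}$. Since $\psi(x+y)\le2\psi(x)+2\psi(y)$, we have $h_0(x+y)\ge\sqrt{f_0(x)f_0(y)}$. Define functions of $\theta_{i+1},\dots,\theta_D$ by
$$f_i=\int f_{i-1}w_i\,d\theta_i,\qquad h_i=\int h_{i-1}\,d\theta_i.$$
By (7) and induction, $h_i(x+y)\ge\sqrt{f_i(x)f_i(y)}$ for every $i$. Taking $i=D$ gives
$$\varphi(t/8)\ge\int e^{-t\psi/2}\prod_iw_i\ge\gamma^{-j}\varphi(t).\qquad∎$$

**Lemma 10.** *Let $0<\tau\le1$. Let $H$ be an $m\times m$ matrix with entries $b_{il}\epsilon_{il}$, where the $b_{il}\ne0$ are deterministic and the $\epsilon_{il}\sim\mathrm{Sk}(\tau)$ are independent. Then*
$$\mathbb P(\operatorname{null}H=j)\le(m+1)4^me^{-\tau mj/48}.$$

*Proof.* Assume $j\ge1$, and let $R_1,\dots,R_m$ be the rows of $H$. For a subspace $V$ of codimension $j$, put $\rho(V)=\max_i\mathbb P(R_i\in V)$. Call $V$ *light* if $\rho(V)<2e^{-\tau m/48}$, and *heavy* otherwise.

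If the row space has codimension $j$, then some $m-j$ rows span it and the other $j$ rows lie in it. So light row spaces have total probability at most $\binom mj(2e^{-\tau m/48})^j\le4^me^{-\tau mj/48}$.

Let $V$ be heavy, and let the index $i$ attain $\rho(V)$. Let $Y$ be distributed like $R_i$, but with $\tau/8$ in place of $\tau$. Apply Lemma 9 with $s=1$ to the images of the vectors $b_{il}e_l$ in $\mathbb F^m/V$, written in a basis consisting of $j$ of these images. This gives
$$\mathbb P(Y\in V)\ge e^{\tau j/6}\rho(V).$$
By Odlyzko's bound, $\mathbb P(Y\in W)\le e^{-\tau m/48}\le\rho(V)/2$ whenever $\dim W\le m/2$.

Let $\ell=\lceil m/2\rceil$, and take independent copies $Y_1,\dots,Y_\ell$ of $Y$, independent of $H$. They are linearly independent vectors of $V$ with probability at least $(\frac12e^{\tau j/6}\rho(V))^\ell$.

Suppose that this happens and that $V$ is the row space. Then some set $Q$ of $m-j-\ell$ rows completes the $Y$'s to a basis of $V$. The other $j+\ell$ rows also lie in $V$. By independence,
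$$\mathbb P(\text{row space}=V)\bigl(\tfrac12e^{\tau j/6}\rho(V)\bigr)^\ell\le\rho(V)^\ell\sum_Q\mathbb P\bigl(\operatorname{span}(Y_1,\dots,Y_\ell,(R_a)_{a\in Q})=V\bigr).$$
For fixed $i$ and $Q$, the events on the right are disjoint as $V$ varies. Cancel $\rho(V)^\ell$ and sum over the countably many possible $V$. Heavy row spaces then have total probability at most $m2^m2^\ell e^{-\tau j\ell/6}\le m4^me^{-\tau mj/12}$. ∎

**Proof of Theorem 1.** We may assume that $n\ge2$ and $\mu n\ge C\log n$ for a large absolute constant $C$. Otherwise the bound is trivial once $c\le1/C$. This assumption forces $n$ to be large. By §2.1 we may use the model (1) with $p=\min(\mu,\frac12)$.

Take
$$\eta=\tfrac1{10},\qquad\tau=8^{-200}p/2,\qquad L=\tau\eta n/300,\qquad\kappa=1.$$
Then $L$ is a positive constant multiple of $d$, so $\eta L\ge8$ for large $n$. Let $H$ have entries $b_{ij}\epsilon_{ij}$ for $i\in S$ and $j\in T$, with independent $\epsilon_{ij}\sim\mathrm{Sk}(\tau)$. We check that the matrices $H_U$ form a test system.

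Since $2L\le\tau m/48$, Lemma 10 and (6) give
$$\mathbb Ee^{L\operatorname{null}H_U}\le e^L(m+1)^24^m\le e^n.$$
This is (R).

For (C), condition on all edges that do not join $S$ to $T$. Then $M_Uv_U$ is a fixed vector plus $\sum_{i\in S,j\in T}g_{ij}u_{ij}$, where
$$u_{ij}=b_{ij}v_je_i+\overline{b_{ij}}\,v_ie_j.$$
For this family of vectors, $q_U(v)=\varphi(\tau)$.

List the coordinates in $S$ first. For $i\in S$, let $E_i$ consist of the pairs $(i,j)$ with $j\in T$ and $v_j\neq0$. These sets satisfy the hypothesis of Lemma 9 with $s\ge m/4$. Since $s\tau\to\infty$, we have $\gamma=\frac12$ for all $t\ge\tau$. By (2) and 200 applications of Lemma 9,
$$\mathbb P(M_Uv_U=y)\le\varphi(p/2)\le2^{-200m}q_U(v)\le e^{-5n}q_U(v).$$
This is (C).

This construction applies to every matrix of the form (1). We may therefore apply Corollary 8, writing the order of the given matrix as $n+1$. Odlyzko's bound allows $\sigma=(1-p)^{n/2}\le e^{-d/2}$. So a repeated dense eigenvalue has probability $O(n^2)e^{-\Omega(d)}$.

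By Lemma 5(b), all eigenvalues are dense with probability $1-e^{-\Omega(d)}$. For large $C$, the total failure probability is at most $e^{-c\mu n}$. ∎

## 5. The sharp threshold

The test system of Section 4 has $L$ equal to a small multiple of $d$. When $d$ is close to $\log n$, we need $L$ to be a large multiple of $\log n$. We obtain this from permutation matrices.

In this section $\mathbb F=\mathbb R$ and all $b_{ij}=1$. Fix an integer $k\ge1$, and let
$$H=P_1+\dots+P_k-P_{k+1}-\dots-P_{2k},$$
where the $P_l$ are independent uniform $m\times m$ permutation matrices. Let $\pi_l(i)$ be the position of the $1$ in row $i$ of $P_l$.

### 5.1 The corank estimate

**Lemma 11.** *For $m$ large in terms of $k$, and every $j$,*
$$\mathbb P(\operatorname{null}H=j)\le e^{5km}m^{-kj/3}.$$

*Proof.* The bound is trivial if $j\le m/\log m$. Suppose that $\operatorname{null}H=j>m/\log m$, and put $\delta=j/(2m)$.

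For a set $I$ of columns, let $f(I)=\operatorname{null}H_{[m],I}$. Choose $I$ to maximize $f(I)-\delta|I|$. Comparison with $[m]$ shows that $f(I)\ge j/2$.

For $i\in I$, let $u_i$ be the image of $e_i$ in the quotient of $\mathbb R^I$ by the row space of $H_{[m],I}$. For every $A\subset I$, maximality gives
$$\dim\operatorname{span}(u_i:i\in A)=f(I)-f(I\setminus A)\ge\delta|A|.$$
By repeatedly removing a maximal linearly independent subfamily, we can partition $I$ into at most $3\log^2m$ classes $I_a$. Each class indexes linearly independent vectors.

On the compact dual of the discrete group generated by the $u_i$, put $\phi_a(\theta)=\sum_{i\in I_a}\theta(u_i)$ and $\phi=\sum_a\phi_a$. The integral $\int|\phi_a|^{2k}$ counts pairs of $k$-tuples from $I_a$ whose vectors have equal sums. By linear independence, it is at most $k!\,m^k$. Hence
$$\|\phi\|_{2k}\le3\sqrt{km}\,\log^2m\le m^{2/3}.$$
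For $1\le s\le2k$ and any prescribed signs, it follows that
$$\#\{(i_1,\dots,i_s)\in I^s:\pm u_{i_1}\pm\dots\pm u_{i_s}=0\}\le\int|\phi|^s\le m^{2s/3}.\tag{8}$$

We now count the tuples $(\pi_1,\dots,\pi_{2k})$ with $\operatorname{null}H=j$. Let $Q$ index rows forming a basis of the row space of $H_{[m],I}$, so that $|Q|=|I|-f(I)$. Let
$$\Omega=\{(i,l):i\notin Q,\ \pi_l(i)\in I\}.$$
Exactly $2k|I|$ pairs $(i,l)$ have $\pi_l(i)\in I$, and at most $2k|Q|$ of them have $i\in Q$. So $|\Omega|\ge2kf(I)\ge kj$.

There are at most $2^{(2k+2)m}$ choices of $(I,Q,\Omega)$. There are then at most $m^{2km-|\Omega|}$ choices of the values $\pi_l(i)$ with $(i,l)\notin\Omega$. These data determine the vectors $u_i$. Each row $i\notin Q$ must satisfy
$$\sum_{l:(i,l)\in\Omega}\pm u_{\pi_l(i)}=0,$$
with the signs from the definition of $H$. By (8), this leaves at most $m^{2|\Omega|/3}$ choices for the values on $\Omega$.

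The number of tuples is therefore at most $2^{(2k+2)m}m^{2km-kj/3}$. Dividing by $(m!)^{2k}\ge(m/e)^{2km}$ proves the lemma. ∎

### 5.2 The comparison estimate

We use two classical theorems.

- **Egorychev–Falikman** [E]. A doubly stochastic $N\times N$ matrix has permanent at least $N!/N^N\ge e^{-N}$.
- **Kolmogorov–Rogozin** [R]. Suppose that each of $s$ independent real random variables lies in any given closed interval of length $a$ with probability at most $1-p$. Then their sum lies in any such interval with probability at most $C_0/\sqrt{ps}$, where $C_0$ is absolute.

**Lemma 12.** *For every fixed $B$ and large $n$, all dense $v$ and all $y$ satisfy*
$$\mathbb P(\mathcal E_U\text{ and }M_Uv_U=y)\le e^{-Bn}q_U(v).$$

*Proof.* Implied constants may depend on $k$ and $\eta$. Put
$$t=\Bigl\lceil\frac{2(k+3)n}{pm}\Bigr\rceil=O\Bigl(\frac n{\log n}\Bigr),\qquad h=2k(m-t).$$
Let $\mathcal F$ be the set of ordered $2k$-tuples of edge-disjoint matchings between $S$ and $T$, each with $m-t$ edges. For $F\in\mathcal F$, we also write $F$ for the union of its matchings and for the adjacency matrix of that union on $U$.

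*Step 1: on $\mathcal E_U$, the graph $G$ contains at least $e^{-4km}(pm/2)^h$ members of $\mathcal F$.*

Delete fewer than $2k$ matchings from the bipartite graph $G[S,T]$. At least $\frac12p|S'||T'|-(k+3)n$ edges remain between any $S'\subset S$ and $T'\subset T$.

Form a network by directing the remaining edges from $S$ to $T$, each with capacity $2/(pm)$. Join a source to $S$, and $T$ to a sink, by arcs of capacity one. Every cut has, for some $S',T'$, capacity at least
$$2m-|S'|-|T'|+\frac{|S'||T'|}m-t=m-t+\frac{(m-|S'|)(m-|T'|)}m\ge m-t.$$
By the max-flow min-cut theorem, there is a flow of value exactly $m-t$.

View this flow as an $S\times T$ matrix. Its row and column sums are at most one, and the total deficit is $t$ on each side. Add $t$ new columns, and spread the deficit of each old row equally among them. Add $t$ new rows in the same way, with zeros in the new $t\times t$ corner. The result is doubly stochastic, and its new entries are at most $1/t$.

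Each nonzero term of its permanent uses a matching of $m-t$ remaining edges. Each such matching occurs in at most $(t!)^2$ terms, whose total is at most $(2/(pm))^{m-t}$. The permanent is at least $e^{-2m}$, so there are at least $e^{-2m}(pm/2)^{m-t}$ such matchings. Choosing $2k$ matchings in turn proves Step 1.

*Step 2: removing the matchings.*

Fix $F\in\mathcal F$. On graphs containing $F$, the map $G\mapsto G\setminus F$ is injective. It multiplies probabilities by $((1-p)/p)^h\ge(2p)^{-h}$. Together with Step 1, this gives
$$\begin{aligned}e^{-4km}(pm/2)^h\,\mathbb P(\mathcal E_U,\ M_Uv_U=y)&\le\sum_{F\in\mathcal F}\mathbb P(F\subset G,\ M_Uv_U=y)\\&\le(2p)^h\sum_{F\in\mathcal F}\mathbb P(M_Uv_U+Fv_U=y)\\&\le(2p)^h\,N_*\,p_*,\end{aligned}\tag{9}$$
where
$$N_*=\max_z\#\{F\in\mathcal F:Fv_U=z\},\qquad p_*=\mathbb P(y-M_Uv_U=Fv_U\text{ for some }F\in\mathcal F).$$

*Step 3: $N_*\le m^{4kt+2km}q_U(v)$.*

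Let $\Pi_l$ be the adjacency matrix on $U$ of the perfect matching between $S$ and $T$ given by $P_l$. The vectors $V=\sum_{l\le k}\Pi_lv_U$ and $V'=\sum_{l>k}\Pi_lv_U$ are independent and identically distributed. By Cauchy–Schwarz,
$$\sup_z\mathbb P(V+V'=z)\le\mathbb P(V=V')=q_U(v).$$

Extend each matching of $F$ to a perfect matching. There are at most $m^{4kt}$ possible lists of added edges, and the list and the perfect matchings together determine $F$. For a fixed list, the equation $Fv_U=z$ prescribes $V+V'$. So it allows at most $(m!)^{2k}q_U(v)$ tuples of perfect matchings. This proves Step 3.

*Step 4: $p_*\le2^m\bigl(O(d^{-1/2})\bigr)^{m/2}$.*

Let $s=\lfloor m/(4k)\rfloor$, and let $T_0\subset T$ index $s$ coordinates of $v_T$ of largest absolute value. Put $a=\min_{j\in T_0}|v_j|$. Since $v$ is dense, $a>0$.

Every $F\in\mathcal F$ has maximum degree at most $2k$. So at least $m/2$ vertices $i\in S$ have no $F$-neighbour in $T_0$, and these satisfy $|(Fv_U)_i|\le2ka$. The event defining $p_*$ therefore requires
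$$|(y-M_Uv_U)_i|\le2ka\tag{10}$$
for at least $m/2$ indices $i\in S$.

Condition on all edges that do not join $S$ to $T_0$. The events (10) become independent. Apply the Kolmogorov–Rogozin inequality to $\sum_{j\in T_0}g_{ij}v_j$, with intervals of length $a/2$. It shows that each event has probability at most $8kC_0/\sqrt{ps}=O(d^{-1/2})$. A union bound over the set of indices proves Step 4.

Substituting Steps 3 and 4 into (9), and using $2km-h=2kt$, we obtain
$$\mathbb P(\mathcal E_U,\ M_Uv_U=y)\le e^{4km}\,4^h\,m^{6kt}\,2^m\bigl(O(d^{-1/2})\bigr)^{m/2}q_U(v).$$
Since $t\log m=O(n)$, the right side is at most $e^{O(n)}d^{-m/4}q_U(v)$. As $m\ge0.45\eta n$ and $d\to\infty$, the lemma follows. ∎

### 5.3 Proof of Theorem 3

Theorem 1 covers $d\ge C\log n$, so assume that $(\frac12+\varepsilon)\log n\le d\le C\log n$. Both $G$ and $G-\mathbf J$ have the form (1) with $b_{ij}=1$.

*Dense eigenvalues are simple.* Take
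$$\eta=e^{-55},\qquad k=\lceil504/\eta\rceil,\qquad L=\tfrac k7\log n,\qquad\kappa=3k.$$
For large $n$ we have $\eta L\ge4(\kappa+1)$ and $2L\le\frac k3\log m$. Lemma 11 and (6) give
$$\mathbb Ee^{L\operatorname{null}H_U}\le e^L(m+1)e^{5km}\le e^{3kn},$$
which is (R). Lemma 12 gives (C). So we have a test system, and $e^{-\eta L/24}\le n^{-3}$.

We apply Corollary 8, writing the order of the given matrix as $n+1$. The column $X_i$ is a fixed vector plus a vector $g$ of $n$ independent Bernoulli$(p)$ variables. If $\dim W<5\eta n$, the condition $X_i\in W$ puts $g$ in a fixed affine space. The points of this space are determined by their coordinates in some set $I$ with $|I|<5\eta n$.

Write $|x|$ for the number of ones in $x\in\{0,1\}^n$. Since $p\le\eta$, every $x$ with $|x|\ge d/5$ satisfies
$$\mathbb P(g=x)\le p^{|x|}\le\eta^{d/5}(p/\eta)^{|x_I|}.$$
Summing over $x_I$ shows that we may take
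$$\sigma=\eta^{d/5}(1+p/\eta)^{5\eta n}\le e^{-6d}\le n^{-3}.$$
By Corollary 8, w.h.p. no dense eigenvalue of $G$ or of $G-\mathbf J$ is repeated.

*Nonzero eigenvalues are dense.* Fix $0<\vartheta\le\frac15$ with $(1-2\vartheta)(\frac12+\varepsilon)>\frac12$. By Lemma 5(a), it suffices to exclude eigenvectors with nonzero eigenvalue whose support $I$ has size $s\le\vartheta/p$.

Such an eigenvector of $G$ forces two independent events.

- The graph $G[I]$ has no isolated vertex, because the eigenvalue is nonzero. It therefore has at least $s/2$ edges. Since $esp\le1$, this has probability at most
$$\binom{\binom s2}{\lceil s/2\rceil}p^{\lceil s/2\rceil}\le(esp)^{s/2}.$$
- No vertex outside $I$ has exactly one neighbour in $I$. This has probability
$$\bigl(1-sp(1-p)^{s-1}\bigr)^{n-s}\le e^{-(1-2\vartheta)sd}.$$

Summing over $I$, the probability that such an eigenvector exists is at most
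$$\sum_{s\ge1}\bigl(e^{3/2}\sqrt{nd}\;e^{-(1-2\vartheta)d}\bigr)^s=o(1).$$

Finally, consider $G-\mathbf J$. Except with probability at most $2^n\vartheta^{n/2}=o(1)$, for every set $I$ with $|I|\le\vartheta/p$ some vertex outside $I$ has no neighbour in $I$. If $v$ is an eigenvector of $G-\mathbf J$ supported on $I$, the eigenvalue equation at that vertex gives $\sum_iv_i=0$. Then $v$ is an eigenvector of $G$ with the same eigenvalue, which we have just excluded. ∎

### 5.4 Proof of Theorem 2

The complement of a graph $G$ has adjacency matrix $-(G-\mathbf J)-\mathrm{Id}$. Its universal vertices are the isolated vertices of $G$. So let $G\sim G(n,p)$ with $p\le\frac12$, and let $i(G)$ be its number of isolated vertices. W.h.p. $G$ has no universal vertex. It therefore suffices to show that w.h.p.

- $G$ has simple spectrum if and only if $i(G)\le1$;
- $G-\mathbf J$ has simple spectrum if and only if $i(G)\le2$.

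The "only if" statements hold for every graph. If $pn\le0.9\log n$, then $i(G)\ge3$ w.h.p. [ER], and nothing remains to be proved. If $pn\ge C\log n$, both matrices have simple spectrum w.h.p. by Theorem 1.

In the remaining range, Theorem 3 shows that w.h.p. only the eigenvalue $0$ can be repeated. We use the theorem of Costello and Vu [CV]: for fixed $a>\frac12$ and $a\log n/n<p<\frac12$, w.h.p. $\operatorname{null}G=i(G)$. This proves the first statement.

For the second, if $i(G)=0$ then $G$ is invertible, so $\operatorname{null}(G-\mathbf J)\le1$. If $i(G)\ge1$, the equation at an isolated vertex shows that
$$\ker(G-\mathbf J)=\Bigl\{v\in\ker G:\sum_iv_i=0\Bigr\}.$$
This space has dimension $i(G)-1$. So $0$ is a repeated eigenvalue of $G-\mathbf J$ exactly when $i(G)\ge3$. ∎
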